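# Spectral sets of integers with $p^\alpha q^\beta$ elements tile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolountzakis and Matolcsi proved that spectral sets with at most five elements tile. We prove that a spectral subset of an arbitrary finite cyclic group tiles whenever its cardinality has at most two distinct prime factors. Together with the rationality of one-dimensional spectra, this proves Fuglede's conjecture for all sets of $p^\alpha q^\beta$ integers, in particular for all sets of fewer than 30 integers. For spectral pairs of any cardinality $n$, we show that a cyclic Sylow subgroup of odd order prime to $n$ can be removed from the ambient group.

## 1. Introduction

Write $e(t)=e^{2\pi it}$. Let $A$ be a set of $n\ge1$ elements of an abelian group and $B$ a set of $n$ characters. We call $(A,B)$ a *spectral pair*, and $A$ *spectral*, if the matrix $(b(a))$ has orthogonal rows, or equivalently orthogonal columns. We identify $\mathbb Z_N$ with its dual through $e(ab/N)$. Fuglede's conjecture [7] asserts that the spectral sets are exactly the translational tiles.

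Kolountzakis and Matolcsi [8] proved that spectral sets with $n\le5$ tile, in every finite abelian group and in $\mathbb Z^d$. They also found a six-point spectral non-tile in $\mathbb Z_8^3$, and hence a counterexample in dimension three. Zhang [16] has recently disproved both directions in dimension two. In dimension one, "spectral $\Rightarrow$ tile" is open. The best previous results known to us are of two kinds.

* **Restricted cardinality, arbitrary $N$.** The implication holds in $\mathbb Z_N$ for $n\le5$ [8]. The case $n=6$ is treated by Bell [1, §10].
* **Restricted $N$.** It holds for $N=p^aq^b$ (Song and Wang [12], and independently Fan and Kiss [5]), for square-free $N$ (Tan and Zhang [13]), for $N=p^aqr$ (Zhang [15]), and for $N=p^2q^2r$ with $r>p^2q^2$ [4].

In the other direction, tiles of $\mathbb Z$ with $p^\alpha q^\beta$ elements are spectral, by Coven and Meyerowitz [2] and Łaba [9]. The preprint [11] removes the restriction on cardinality in that direction.

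Our main result is the spectral counterpart of the Coven–Meyerowitz theorem.

**Theorem 1.** *Let $N$ be arbitrary, and let $(A,B)$ be a spectral pair in $\mathbb Z_N$. If $|A|$ has at most two distinct prime factors, then $A$ tiles $\mathbb Z_N$, with a complement depending only on $B$.*

For tilings, Tijdeman's theorem [14] removes from the modulus all primes not dividing $|A|$. We prove a spectral analogue for odd primes. The case $k=1$ is due to Tan and Zhang [13].

**Theorem 2.** *Let $H$ be a finite abelian group, and let $(A,B)$ be a spectral pair of size $n$ in $\mathbb Z_{\ell^k}\times H$, where $\ell$ is an odd prime not dividing $n|H|$. Then the projections of $A$ to $H$ and of $B$ to $\widehat H$ form a spectral pair of size $n$.*

**Corollary 3.** *Suppose that $n$ has at most two distinct prime factors.*

*(a) If a bounded measurable set $\Omega\subset\mathbb R$ of positive measure has a spectrum $\Gamma+\mathbb Z$, with $\Gamma\subset\mathbb Q\cap[0,1)$ and $|\Gamma|=n$, then $\Omega$ tiles $\mathbb R$.*

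*(b) For $A\subset\mathbb Z$ with $|A|=n$, the following are equivalent: $A$ is spectral; $A+[0,1)$ is spectral in $\mathbb R$; $A$ tiles $\mathbb Z$.*

Thus the size of a counterexample in $\mathbb Z$ must be one of $30,42,60,66,\dots$. Theorem 2 also extends the square-free theorem.

**Corollary 4.** *Fuglede's conjecture holds in $\mathbb Z_{p^km}$ for every prime $p$, every $k\ge0$, and every odd square-free $m$ prime to $p$.*

We do not settle the one-dimensional conjecture for general $n$. The proofs of Theorems 1 and 2 are self-contained. Corollary 3(b) uses the rationality theorem in the preprint of Fu and Song [6]. The tile-to-spectral halves of the corollaries are known.

The proof of Theorem 2 uses $\ell$-adic divisibility, as does [13], and fails for $\ell=2$. The main work is therefore in $\mathbb Z_{2^kp^aq^b}$ with $n$ odd. In §§4–5 we decompose the Hadamard matrix into rank-one blocks, in the manner of a fast Fourier transform. This removes the prime 2. It also gives a short proof of the known two-prime case (§6), whose last step is the comparison of denominators introduced by Song and Wang [12].

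## 2. Vanishing sums

For a set or multiset $D$ in $\mathbb Z_d$, put $\widehat D(z)=\sum_{\gamma\in D}e(\gamma z/d)$. For a prime $\ell\mid d$, an *$\ell$-cycle* is a coset of the subgroup of order $\ell$. We use two standard facts.

**(G)** By Galois conjugation, whether $\widehat D(z)=0$ depends only on the order of $z$. We write $\Phi_t\mid D$ if $\widehat D$ vanishes at the elements of order $t$.

**(L)** If $\widehat D$ vanishes on a coset $z+W$ of a subgroup $W$, then $\widehat{D\cap Y}(z)=0$ for every coset $Y$ of the annihilator $W^\perp$. This is Fourier inversion on $W$.

The next two lemmas are also standard.

**Lemma 2.1.** *Let $\zeta$ be a primitive $\ell^s$-th root of unity, where $s\ge1$. Let $\ell\nmid m$ and $\varphi:\mathbb Z_{\ell^s}\to\mathbb Q(e(1/m))$. Then $\sum_x\varphi(x)\zeta^x=0$ if and only if $\varphi$ is constant on every $\ell$-cycle.*

*Proof.* The minimal polynomial of $\zeta$ over $\mathbb Q(e(1/m))$ is $\sum_{i<\ell}X^{i\ell^{s-1}}$. Its multiples of degree less than $\ell^s$ are exactly the polynomials with coefficients as described. ∎

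**Lemma 2.2.** *Let $d>1$, and let $S\subset\mathbb Z_d$ be a set with $\Phi_d\mid S$.*

*(i) If $d$ has at most two distinct prime factors, then $S$ is a disjoint union of cycles.*

*(ii) Suppose that $\mathbb Z_d=\mathbb Z_{2^r}\times\mathbb Z_{p^f}\times\mathbb Z_{q^g}$, with $r,f,g\ge1$, and that $S$ contains no 2-cycle. Put $h=2^{r-1}$. Let $X$ be a $p$-cycle of $\mathbb Z_{p^f}$ and $Y$ a $q$-cycle of $\mathbb Z_{q^g}$. Then $S\cap(\{c,c+h\}\times X\times Y)$ is a union of $p$-cycles, a union of $q$-cycles, or a **checkerboard***
$$(\{c\}\times I\times J)\ \cup\ (\{c+h\}\times I^c\times J^c),$$
*where $X=I\sqcup I^c$ and $Y=J\sqcup J^c$ are partitions into nonempty sets.*

*Proof.* For (ii), apply Lemma 2.1 in each coordinate in turn. It gives
$$1_S(c,x,y)-1_S(c+h,x,y)=\alpha(x)+\beta(y)\quad\text{on }X\times Y,$$
with $\alpha,\beta$ integer-valued. Since $S$ has no 2-cycle, this function determines the intersection. If $\alpha$ or $\beta$ is constant, we get cycles. Otherwise, since the sum lies in $\{-1,0,1\}$, each takes exactly two consecutive values, and we get a checkerboard.

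For (i) with two primes, $1_S$ itself has the form $\alpha(x)+\beta(y)$ on each product of cycles. Its values lie in $\{0,1\}$, so $\alpha$ or $\beta$ is constant. The case of one prime is Lemma 2.1. ∎

## 3. Proof of Theorem 2

Write $a=(a_0,a_1)$ and $b=(b_0,b_1)$, with pairing $e(a_0b_0/\ell^k)\,b_1(a_1)$. We must show that
$$\sum_{a\in A}b_1'(a_1)\overline{b_1(a_1)}=0\qquad(b\ne b'\in B).\tag{3.1}$$
The projected matrix is then Hadamard, so both projections are injective. If $b_0=b_0'$, then (3.1) is the given orthogonality. We now fix $s\ge1$ and treat all pairs for which $b_0'-b_0$ has order $\ell^s$.

Such a pair lies in one class $B'$ of $B$, where the classes are determined by $b_0$ modulo $\ell^{k-s}$. After translating $B$, we may write $b_0=\ell^{k-s}y(b)$ for $b\in B'$. Fix $0\le x<\ell^{s-1}$ and put
$$A_i=\{a\in A:a_0\equiv x+i\ell^{s-1}\pmod{\ell^s}\},\qquad i\in\mathbb Z_\ell.$$
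Let $P_i$ be the matrix of multiplication by $1_{A_i}$ in the orthogonal basis $B$ of $\mathbb C^A$. Thus
$$P_i(b,b')=\frac1n\sum_{a\in A_i}b'(a)\overline{b(a)},\qquad P_iP_j=\delta_{ij}P_i.$$

Suppose that exactly one of $b,b'$ is in $B'$. Then $b_0'-b_0$ has order $\ell^{s'}$ with $s'>s$. By Lemma 2.1, the vanishing sum $\sum_a b'(a)\overline{b(a)}$ vanishes on each class of $a_0$ modulo $\ell^{s'-1}$. Hence $P_i(b,b')=0$. We may therefore restrict all $P_i$ to $B'\times B'$ and retain their multiplication rules.

Put $\omega=e(1/\ell)$. For $b,b'\in B'$, with $\delta=y(b')-y(b)$, we have
$$P_i(b,b')=\frac1n\,e(x\delta/\ell^s)\,\omega^{i\delta}c_i(b,b'),\qquad c_i(b,b')=\sum_{a\in A_i}b_1'(a_1)\overline{b_1(a_1)}.$$
If $\ell\nmid\delta$, orthogonality and Lemma 2.1 show that $c_i(b,b')=c(b,b')$ is independent of $i$.

Give the matrix position $(b,b')$ the degree $\delta\bmod\ell$. Degrees add under matrix multiplication. For $t\in\mathbb Z_\ell\setminus\{0\}$, put $X_t=\sum_i\omega^{-ti}P_i$. Summing over $i$ shows that $X_t=D_t+S_t$, where $D_t$ has degree $0$, and $S_t$ has degree $t$ with entries
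$$\frac{\ell}{n}\,e(x\delta/\ell^s)\,c(b,b').$$
We have $X_t^2=X_{2t}$, and the degrees $0,t,2t$ are distinct because $\ell$ is odd. Comparing the parts of degree $2t$ gives $S_t^2=S_{2t}$. Since $2^{\ell-1}\equiv1\pmod\ell$,
$$S_t=S_t^{\,2^{\ell-1}}.$$

The entries of $S_t$ lie in $\ell R$, where $R=\mathbb Z[1/n,\ e(1/(\ell^k|H|))]$. Iterating the last identity puts them in $\bigcap_j\ell^jR$. This intersection is zero, since $R$ is free over $\mathbb Z[1/n]$ and $\ell\nmid n$. So $c_i(b,b')=0$ whenever $\ell\nmid\delta$. Summing over $i$ and $x$ gives (3.1). ∎

## 4. Bricks and cycles

Throughout §§4–5, $(A,B)$ is a spectral pair of size $n$ in $\mathbb Z_N$. We assume that $N=EM$, where $M$ has no prime factors other than the distinct primes $p,q$, and
$$\text{either } E=1,\quad\text{or } E\text{ is a power of 2 and }n,p,q\text{ are odd.}$$

For nonempty $C\subset A$, let $d=d(C)$ be the order of the subgroup generated by $C-C$. Choose a base point $a_0\in C$ and write the points of $C$ as $a_0+(N/d)\gamma$. In this way we regard $C$ as a subset of $\mathbb Z_d$ whose differences generate $\mathbb Z_d$. Elements of $B$ are reduced modulo $d$ when used as frequencies. Orthogonality gives
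$$\sum_{b\in B}e((\gamma-\gamma')b/d)=0\qquad(\gamma\ne\gamma'\in C).\tag{4.1}$$
Hence, for $D,D'\subset C$ and $z\in\mathbb Z_d$,
$$\sum_{b\in B}\widehat D(b-z)\overline{\widehat{D'}(b-z)}=n|D\cap D'|.\tag{4.2}$$

If $Q\subset B$ lies in a single class $s$ modulo $d$, then (4.2) with $D=D'=C$ gives $|C||Q|\le n$. We call $C\times Q$ a **brick** if equality holds. In that case $Q$ contains every element of $B$ in the class $s$, and
$$\widehat C(b-s)=0\qquad(b\in B\setminus Q).\tag{4.3}$$

**Lemma 4.1.** *Let $|C|>1$ and $d=d(C)$. Suppose that $B=B_1\sqcup B_2$, where*

* *$B_1$ is a union of sets $Q$ for which $C\times Q$ is a brick;*
* *the multiset $B_2\bmod d$ is a sum of $p$-cycles and $q$-cycles.*

*Then the set $S$ of residues of $B_1$ modulo $d$ is a disjoint union of $p$-cycles and $q$-cycles.*

*Proof.* Assume that $S\ne\emptyset$. Each $s\in S$ is the residue of exactly $\mu=n/|C|$ elements of $B$. Call distinct $\gamma,\gamma'\in C$ **adjacent** if $\gamma-\gamma'$ is prime to $\gcd(d,M)$. For such a pair, each cycle in $B_2$ contributes zero to (4.1). Therefore
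$$\widehat S(\gamma-\gamma')=0\qquad\text{for adjacent }\gamma,\gamma'.\tag{4.4}$$

If $E>1$, then $|C|$ and $\mu$ are odd. A sum of an odd number of roots of unity of 2-power order is nonzero. So in this case (4.3) gives:
$$\text{if }s\in S,\ b\in B,\text{ and }b-s\text{ has 2-power order in }\mathbb Z_d,\text{ then }b\in B_1\text{ and }b\equiv s.\tag{4.5}$$

Suppose first that $d$ has at most two prime factors. Modulo each of them, $C$ meets at least two classes. For any two nonconstant colourings of a set, some pair differs in both colours. Hence some difference of $C$ has order $d$, and $\Phi_d\mid S$. Lemma 2.2(i) finishes the proof, since (4.5) excludes 2-cycles when $E>1$.

It remains to treat $d=2^rp^fq^g$ with $r,f,g\ge1$. Use coordinates $\gamma=(u,v,w)$ and $z=(c,x,y)$ in which the pairing is
$$e(uc/2^r+vx/p^f+wy/q^g).$$
Two points of $C$ are adjacent when they differ both in $v\bmod p$ and in $w\bmod q$. Both parities of $u$ occur in $C$. Call $(x,y)$ the *shadow* of $z$. By (4.5), the points of $S$ have distinct shadows, and none of these is the shadow of an element of $B_2$.

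Let $\mathfrak a$ be the ideal of $\mathbb Z[e(1/d)]$ generated by $1-e(1/2^r)$. It is a proper ideal, modulo which all odd integers and all $2^r$-th roots of unity equal 1. Thus $\widehat C(z)\bmod\mathfrak a$ depends only on the shadow of $z$. With (G), this gives:
$$\text{if }\widehat C(z)=0\text{ and the orders of }z,z'\text{ have the same odd part, then }\widehat C(z')\in\mathfrak a.\tag{4.6}$$

Adjacent pairs exist, by the colouring remark. Let $2^{r'}$ be the largest order of $u-u'$ over adjacent pairs. Reducing $c$ modulo $2^{r'}$ maps $S$ injectively onto a set $S'\subset\mathbb Z_{d'}$, where $d'=2^{r'}p^fq^g$. This set has no 2-cycle, and $\Phi_{d'}\mid S'$ by (4.4).

**Step 1: $S'$ is a disjoint union of $p$-cycles and $q$-cycles.**

Suppose not. By Lemma 2.2, $r'\ge1$ and some coset meets $S'$ in a checkerboard $K_1$. Since $p,q\ge3$, the orders of differences in $K_1$ have $p$, $q$ and $pq$ among their odd parts. By (4.3) and (4.6),
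$$\widehat C(z)\in\mathfrak a\quad\text{whenever the odd part of the order of }z\text{ is }p,\ q\text{ or }pq.\tag{4.7}$$

Let $C_{ij}=\{\gamma\in C:v\equiv i\bmod p,\ w\equiv j\bmod q\}$. Fourier inversion and (4.7) give $pq|C_{ij}|\equiv|C|\pmod{\mathfrak a}$, so every $C_{ij}$ is nonempty. Any two points of $C$ therefore have a common neighbour. It follows that some adjacent pair has $u-u'$ odd. Thus $r'=r$ and $S'=S$. With the notation of Lemma 2.2, write
$$K_1=(\{c_1\}\times I\times J)\cup(\{c_1+h\}\times I^c\times J^c).$$

*We first find a complementary checkerboard.* Take $z_0\in\{c_1\}\times I\times J^c$. By (4.2), $\sum_b|\widehat C(b-z_0)|^2=n|C|$ is odd. So $\widehat C(b-z_0)\notin\mathfrak a$ for some $b\in B$.

Suppose that the shadow of $b$ is outside $X\times Y$. If $x_b\notin X$, choose $s\in K_1$ with the same $y$-coordinate as $z_0$. Otherwise choose $s\in K_1$ with the same $x$-coordinate as $z_0$. Then the orders of $b-s$ and $b-z_0$ have the same odd part, contradicting (4.3) and (4.6). So the shadow of $b$ is in $X\times Y$, and by (4.7) it equals the shadow of $z_0$.

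The shadow of any $p$-cycle or $q$-cycle through $b$ meets the shadow of $K_1$. Hence $b\in B_1$. Lemma 2.2(ii) and the distinctness of shadows now show that $S$ contains
$$K_2=(\{c_2\}\times I\times J^c)\cup(\{c_2+h\}\times I^c\times J),$$
where $c_2-c_1$ has order $2^\rho\ge4$. Put $K=K_1\cup K_2$. The elements of $B$ with shadow in $X\times Y$ are exactly the $pq\mu$ elements with residue in $K$.

*Next we examine one parity class of $C$.* Put $\chi(\gamma)=e(u(c_2-c_1)/2^r)$. Let $\gamma,\gamma'$ be adjacent, with $\delta=u-u'$ even. By (4.4), (G) and (L), the part of $\widehat S(\gamma-\gamma')$ with shadows in $X\times Y$ vanishes. Thus
$$0=\widehat K(\gamma-\gamma')=2\sigma_I\sigma_J\bigl(e(c_1\delta/2^r)-e(c_2\delta/2^r)\bigr),$$
where $\sigma_I=\sum_{x\in I}e((v-v')x/p^f)=-\sigma_{I^c}$, and $\sigma_J$ is defined similarly. Both are nonzero by Lemma 2.1. Hence $\chi(\gamma)=\chi(\gamma')$.

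Split $C$ by the parity of $u$, and let $C^*$ be the part of odd cardinality. The differences between $K_1$ and $K_2$ include elements of orders $2^\rho p$, $2^\rho q$ and $2^\rho pq$. So $\widehat C$ vanishes at these orders. As $\rho\ge2$, (L) shows that $\widehat{C^*}$ does too. Consequently
$$\sum_{\gamma\in C^*\cap C_{ij}}\chi(\gamma)$$
is independent of $(i,j)$. It is nonzero because $|C^*|$ is odd. Therefore any two points of $C^*$ have a common neighbour in $C^*$, and $\chi$ is constant on $C^*$. For $D=C^*\cap C_{00}$ we obtain
$$0<|D|=|C^*|/(pq)<|C|/(pq).\tag{4.8}$$

*Finally we compute $|D|$ from (4.2).* The characters in $K$ are all proportional on $D$. So $|\widehat D(b-s)|$ is independent of $s\in K$, and it equals $|D|$ if the residue of $b$ is in $K$.

Now let $b\in B$ have shadow outside $X\times Y$. Choose $j\in\{1,2\}$ with $c_b\notin\{c_j,c_j+h\}$. Let $W$ be the subgroup of order $2pq$. Every element of the coset $b-K_j+W$ has the same order as some element of $b-K_j$. Indeed, the order of the first coordinate is constant on this coset, and the other two can be matched as they were for $z_0$. So $\widehat C$ vanishes on the coset, and (L) gives $\widehat D(b-s)=0$ for $s\in K_j$.

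Thus (4.2) reads $n|D|=pq\mu|D|^2$. This gives $|D|=|C|/(pq)$, contradicting (4.8).

**Step 2: each $p$-cycle or $q$-cycle of $S'$ is the image of a cycle of $S$.**

We may assume that $r'<r$, and by symmetry we treat a $p$-cycle. After translating $B$, its preimage in $S$ consists of
$$s_t=(c_t,\ tp^{f-1},\ 0),\qquad t\in\mathbb Z_p,$$
where $c_0=0$ and $2^{r'}\mid c_t$. We must prove that every $c_t$ is zero. Put $\omega=e(1/p)$ and
$$C_i=\{\gamma\in C:v\equiv i\bmod p\},\qquad F_i(c,y)=\sum_{\gamma\in C_i}e(uc/2^r+wy/q^g).$$
For $t\ne0$ we have $\widehat C(s_t)=0$, so $F_i(c_t,0)$ is independent of $i$ by Lemma 2.1. The sum of these numbers over $i$ is nonzero, since $|C|$ is odd. So every $C_i$ is nonempty.

Take an adjacent pair $\gamma_1,\gamma_2$ and a point $\gamma_3$ in a third class modulo $p$. After interchanging $\gamma_1,\gamma_2$ if necessary, $\gamma_3$ is adjacent to $\gamma_1$. Let $C_{i_0}$ contain $\gamma_1$. Every point of $C\setminus C_{i_0}$ is adjacent to one of $\gamma_1,\gamma_2,\gamma_3$. By the definition of $r'$, the residue $u\bmod 2^{r-r'}$ is therefore constant on $C\setminus C_{i_0}$.

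Move the base point into $C\setminus C_{i_0}$ and relabel. Then $i_0\ne0$, and
$$u\text{ is even and }e(uc_t/2^r)=1\quad\text{on }C\setminus C_{i_0},\text{ for all }t.\tag{4.9}$$
In particular,
$$F_i(c_t,0)=|C_0|\qquad\text{for all }i\text{ and all }t\ne0.\tag{4.10}$$
Summing over $i$ modulo $\mathfrak a$ shows that $|C_0|$ is odd.

Let $B^t=\{b\in B:x_b=tp^{f-1}\}$. If $b$ lies in none of these sets, then $x_b$ has order at least $p^2$, and (4.3), (G) and (L) give $\widehat{C_i}(b)=0$ for all $i$.

For $b\in B^t$ with residue $(c,tp^{f-1},y)$, put $\lambda_b=F_0(c,y)$. For $t'\ne t$ we have $\widehat C(b-s_{t'})=0$. By Lemma 2.1 and (4.9),
$$F_i(c,y)=\lambda_b\quad(i\ne i_0),\qquad F_{i_0}(c-c_{t'},y)=\lambda_b.$$
If $b\equiv s_t$, then $\lambda_b=|C_0|$. Otherwise $\widehat C(b-s_t)=0$ as well, so $F_{i_0}(c-c_t,y)=-(p-1)\lambda_b$. Subtracting gives
$$p\lambda_b=F_{i_0}(c-c_{t'},y)-F_{i_0}(c-c_t,y)\in\mathfrak a\qquad(b\in B^t,\ b\not\equiv s_t,\ t'\ne t).\tag{4.11}$$

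*Two of the $c_t$ coincide.* Choose $\gamma^*=(u^*,v^*,w^*)\in C$ with $u^*$ odd. It lies in $C_{i_0}$. For $\gamma\in C_0$, the first coordinate of $\gamma-\gamma^*$ is odd and the second is prime to $p$. By (G) and (L), the sum (4.1) for this pair still vanishes when restricted to those $b$ with $2c_b=0$ and $px_b=0$. Sum over $\gamma\in C_0$ and apply Lemma 2.1. We find that
$$\sum_{b\in B^t,\ 2c_b=0}\lambda_b\,e(-u^*c_b/2^r-w^*y_b/q^g)$$
is independent of $t$. By (4.11), modulo $\mathfrak a$ it equals $\mu|C_0|\equiv1$ if $2c_t=0$, and equals $0$ otherwise. As $c_0=0$, every $c_t$ lies in $\{0,2^{r-1}\}$. Since $p\ge3$, there are $t_1\ne t_2$ with $c_{t_1}=c_{t_2}$.

*All of the $c_t$ vanish.* Put $\Lambda_t=\sum_{b\in B^t}|\lambda_b|^2$. The equality in (4.11), with $t=t_1$ and $t'=t_2$, gives $\Lambda_{t_1}=\mu|C_0|^2$. Choose $i\notin\{0,i_0\}$. Applying (4.2) to $C_i$ and $C_0$ gives $\sum_t\omega^{it}\Lambda_t=0$. By Lemma 2.1, all $\Lambda_t$ are equal. Applying (4.2) to $C_0$ now gives
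$$n|C_0|=p\mu|C_0|^2,$$
so $|C_0|=|C|/p$. By (4.9) and (4.10), all $C_i$ with $i\ne i_0$ have this size, and hence so does $C_{i_0}$. Then (4.10) forces $e(uc_t/2^r)=1$ throughout $C$. Since $C$ generates $\mathbb Z_d$, we get $c_t=0$. ∎

## 5. Splitting trees, and removal of the prime 2

A *cell* is a nonempty intersection of $A$ with a residue class modulo a divisor of $M$. A cell $C$ lies in one class modulo $N/d(C)$. If $\ell\in\{p,q\}$ divides $d(C)$, this class consists of $\ell$ classes modulo $\ell N/d(C)$. Their intersections with $C$ are the *$\ell$-parts* of $C$. Nonempty $\ell$-parts are again cells.

**Proposition 5.1.** *Under the assumptions of §4, the following hold.*

*(i) The reductions of $A$ and $B$ modulo $M$ form a spectral pair of size $n$.*

*(ii) For each $b\in B$ there is a tree $\mathcal T_b$ of cells, with root $A$ and singleton leaves, with the following property. Every internal node $C$ is **split by** a prime $\ell\in\{p,q\}$ dividing $d(C)$. This means that its children are its $\ell$-parts, each of size $|C|/\ell$, and that $B$ has at least $\ell n/|C|$ elements congruent to $b$ modulo $d(C)/\ell$.*

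*Proof.* We repeatedly modify a partition of $A\times B$ into bricks whose first factors are cells. We start with the bricks $A\times\{b\}$.

Suppose that $C\times Q_1,\dots,C\times Q_\ell$ are current bricks whose residues modulo $d(C)$ form an $\ell$-cycle, where $\ell\in\{p,q\}$. A *move* replaces them by $C_1\times Q,\dots,C_\ell\times Q$, where $Q=\bigcup Q_j$ and the $C_i$ are the $\ell$-parts of $C$.

The new rectangles are bricks. Indeed, $Q$ lies in one class modulo $d(C)/\ell$, and $d(C_i)$ divides $d(C)/\ell$ whenever $C_i$ is nonempty. So $|C_i||Q|\le n$. These products sum to $\ell n$, so each equals $n$.

For fixed $b$, the bricks induce a partition of $A$, which a move can only refine. Fix $a\ne a'$. It follows that the set of $b$ for which $(a,b)$ and $(a',b)$ lie in different bricks is the disjoint union of the sets $Q$ from those earlier moves that put $a,a'$ in different parts. Call these the *separating moves* for $a,a'$.

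We claim that a move is possible unless all first factors are singletons. Let $C$ be a first factor of maximal size, with $|C|>1$, and let $d=d(C)$. Choose $a,a'\in C$ that are adjacent in the sense of §4. Every divisor of $M$ dividing $a-a'$ then divides $N/d$. So any cell containing $a$ and $a'$ contains $C$. By maximality, $C$ is the only current first factor containing both.

Let $B_1$ be the union of the second factors of the current bricks with first factor $C$. Then $B_2=B\setminus B_1$ is the disjoint union of the sets $Q$ from the separating moves for $a,a'$. Consider one such move, with cell $C^+\supset C$ and prime $\ell$. Modulo $d(C^+)$, its set $Q$ is an $\ell$-cycle with constant multiplicity. We have
$$\operatorname{ord}(a-a')\mid d\mid d(C^+).$$
These three numbers contain the same power of $\ell$, because $a,a'$ lie in different $\ell$-parts of $C^+$. So $Q$ is also an $\ell$-cycle with constant multiplicity modulo $d$. Lemma 4.1 applies, and any cycle that it provides gives a move.

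Each move strictly refines some of the partitions of $A$. The process therefore ends, with all first factors singletons. The moves with $b\in Q$ form the tree $\mathcal T_b$, which proves (ii).

At the end, for any $a\ne a'$, the sets $Q$ from their separating moves partition $B$. Since $E$ is prime to $pq$, each satisfies
$$\sum_{b\in Q}e(E(a-a')b/N)=0,$$
as the sum is a multiple of the sum of all $\ell$-th roots of unity. Hence the matrix $(e(ab/M))$ has orthogonal rows. This proves (i). ∎

## 6. Groups with two prime factors

We now reprove the theorem of [12] and [5], in a form that makes the complement depend only on $B$.

A *level* of $\mathbb Z_N$ is a prime power $\ell^j>1$ dividing $N$. An element $z$ *has level* $\ell^j$ if $\ell^{j-1}\mid z$ and $\ell^j\nmid z$. If $\ell^k\,\|\,N$, the *dual* of $\ell^j$ is $(\ell^j)^*=\ell^{k+1-j}$. Thus $z$ has level $(\ell^j)^*$ exactly when $\ell^j\,\|\operatorname{ord}z$.

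For a set $\mathcal L$ of levels, put $\pi(\mathcal L)=\prod_{\ell^j\in\mathcal L}\ell$. Let $T_{\mathcal L}$ consist of the $z\in\mathbb Z_N$ whose $j$-th base-$\ell$ digit (the coefficient of $\ell^{j-1}$) is zero for every $\ell^j\in\mathcal L$. This is the standard complement from [2].

**Lemma 6.1.** *Let $N$ be arbitrary. Suppose that every nonzero difference of $A\subset\mathbb Z_N$ has a level in $\mathcal L$. Then $|A|\le\pi(\mathcal L)$. If equality holds, then $A\oplus T_{\mathcal L}=\mathbb Z_N$, and $\mathcal L$ is the set of levels $t$ with $\Phi_t\mid A$.*

In the case of equality we say that $A$ has *type* $\mathcal L$. By the lemma, a set has at most one type.

*Proof.* No difference of $T_{\mathcal L}$ has a level in $\mathcal L$, so the sum $A+T_{\mathcal L}$ is direct. Also $|T_{\mathcal L}|=N/\pi(\mathcal L)$. This gives the inequality and the tiling.

Factoring $\widehat{T_{\mathcal L}}$ over the digits shows that it is nonzero at elements of order $t\in\mathcal L$. So the tiling implies $\Phi_t\mid A$ for these $t$. No further level can occur, because $\Phi_{\ell^j}(1)=\ell$ and $|A|=\pi(\mathcal L)$. ∎

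**Proposition 6.2.** *If $N$ has at most two distinct prime factors and $(A,B)$ is a spectral pair in $\mathbb Z_N$, then for some $\mathcal L$ the set $A$ has type $\mathcal L$ and $B$ has type $\mathcal L^*$.*

*Proof.* We use induction on $N$, the case $N=1$ being trivial. Put $n=|A|$. The first two cases are familiar reductions; compare [10] and [5].

**Case 1: some level $\ell^j$ is not a level of any difference of $A$.**

Write $\mathbb Z_N=\mathbb Z_{\ell^k}\times\mathbb Z_m$ with $\ell\nmid m$. In the first coordinate, delete digit $j$ from the elements of $A$ and digit $k+1-j$ from the elements of $B$. This gives $A',B'$ in $\mathbb Z_{N/\ell}$. The digit deleted from $A$ is determined by the preceding digits, so $|A'|=n$.

Suppose that a nonzero difference of $B$ has order $\ell^it$, with $t\mid m$, so that $\Phi_{\ell^it}\mid A$. For $i\ge1$, Lemma 2.1 restates this as follows: a character of order $t$ has equal sums on the $\ell$ subclasses modulo $\ell^i$ of each class of $A$ modulo $\ell^{i-1}$. There are three possibilities.

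* If $i<j$, the new difference has order $\ell^it$, and $\Phi_{\ell^it}\mid A'$.
* If $i>j$, the new difference has order $\ell^{i-1}t$, and $\Phi_{\ell^{i-1}t}\mid A'$.
* If $i=j$, the new difference has order $\ell^{i'}t$ for some $i'<j$. At most one subclass of each class is occupied, so all the sums are zero. Hence $\Phi_{\ell^{i'}t}\mid A'$, and also $\Phi_t\mid A$.

So $(A',B')$ is a spectral pair of size $n$, with types $\mathcal L'$ and $(\mathcal L')^*$ by induction. Obtain $\mathcal L$ by replacing each $\ell^i\in\mathcal L'$ with $i\ge j$ by $\ell^{i+1}$. Then $A$ has type $\mathcal L$. For a difference of $B$ as above with $i\ne j$, the type of $B'$ shows that $\ell^i$ or $t$ is in $\mathcal L$. If $i=j$, then $t\in\mathcal L$ by Lemma 6.1. So $B$ has type $\mathcal L^*$.

**Case 2: $B$ is a union of $\ell$-cycles for one prime $\ell$.**

Let $B'$ be the set of residues of $B$ modulo $N/\ell$. For $0\le i<\ell$, put $A_i=\{z\in\mathbb Z_{N/\ell}:i+\ell z\in A\}$. As $\Phi_\ell\mid A$, we have $|A_i|=n/\ell=|B'|$. By (L), each $(A_i,B')$ is a spectral pair. By induction and the uniqueness of the type of $B'$, all $A_i$ have the same type $\mathcal L'$.

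Obtain $\mathcal L$ by replacing each $\ell^j\in\mathcal L'$ by $\ell^{j+1}$ and adjoining $\ell$. Then $A$ has type $\mathcal L$. A nonzero difference of $B$ either has order $\ell$ or reduces to a nonzero difference of $B'$. So $B$ has type $\mathcal L^*$.

**Case 3: neither case applies.** We derive a contradiction.

Here $d(A)=N$. Take the trees of Proposition 5.1, with $E=1$. If the root of $\mathcal T_b$ is split by $\ell$, then $B$ contains the $\ell$-cycle through $b$. Since Case 2 fails, $N$ has two prime factors $p<q$. Moreover, there are $b,b'\in B$ such that $B$ contains neither the $q$-cycle through $b$ nor the $p$-cycle through $b'$. The root of $\mathcal T_{b'}$ is split by $q$. We record one observation.

$(*)$ *If a node $X$ of $\mathcal T_b$ has $|X|=n/p^k$ and $d(X)=N/p^k$, then it is split by $p$, and $B$ contains a coset of the subgroup of order $p^{k+1}$.*

Indeed, if $X$ is split by $\ell$, then $B$ contains $\ell p^k$ elements congruent to $b$ modulo $N/(\ell p^k)$. These form a full coset, so $\ell\ne q$ by the choice of $b$.

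Let $p^K\,\|\,N$. We prove the following for $k=0,\dots,K$:

> Each class of $A$ modulo $p^k$ is a node of $\mathcal T_b$, has size $n/p^k$, and is equidistributed modulo $q$.

For $k=0$ this follows from the root of $\mathcal T_{b'}$. Assume it for some $k<K$. Since Case 1 fails, some class modulo $p^k$ has a difference of level $p^{k+1}$, and $(*)$ applies to it. The resulting coset in $B$ makes $A$ equidistributed modulo $p^{k+1}$. So $(*)$ applies to every class $X$ modulo $p^k$, and all classes modulo $p^{k+1}$ are nodes of the required size.

Let $X'$ be a child of $X$, and let $\theta_j$ be the proportion of $X'$ that is congruent to $j$ modulo $q$. We have three constraints.

1. **$0\le\theta_j\le p/q<1$.** This holds because $X$ is equidistributed modulo $q$ and $|X'|=|X|/p$.

2. **$\theta_j-\theta_{j'}\in\mathbb Z[1/p]$.** Descend from $X'$ in $\mathcal T_b$, stopping at the first node that is a leaf or is split by $q$. These nodes partition $X'$ and have sizes of the form $|X'|/p^i$. Each either lies in one class modulo $q$ or is equidistributed modulo $q$.

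3. **$\theta_j\in\mathbb Z[1/q]$.** The maximal nodes of $\mathcal T_{b'}$ lying in a single class modulo $p^{k+1}q$ partition $A$. Since the root is split by $q$, the splits by $p$ above such a node occur at distinct levels among $p,\dots,p^{k+1}$. So its size lies in $(n/p^{k+1})\mathbb Z[1/q]$.

By 2 and 3, the differences $\theta_j-\theta_{j'}$ are integers. By 1, they are zero. This completes the induction on $k$.

For $k=K$, each class $X$ satisfies the hypothesis of $(*)$, although $p\nmid d(X)$. This is the required contradiction. ∎

## 7. Proofs of the remaining results

**Proof of Theorem 1.** Let $n=|A|$, and let $M$ be the largest divisor of $N$ all of whose prime factors divide $n$. Apply Theorem 2 to each odd prime that divides $N$ but not $n$. By (G), the reductions of $A$ and $B$ form a spectral pair of size $n$ in $\mathbb Z_{EM}$. Here $E$ is a power of 2, and $E=1$ if $n$ is even.

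By Proposition 5.1(i), the reductions modulo $M$ also form a spectral pair of size $n$. By Proposition 6.2 and Lemma 6.1,
$$(A\bmod M)\oplus T_{\mathcal L}=\mathbb Z_M,$$
where $\mathcal L$ is determined by $B\bmod M$. Reduction modulo $M$ is injective on $A$. So the preimage of $T_{\mathcal L}$ in $\mathbb Z_N$ is a tiling complement of $A$. ∎

**Proof of Corollary 3.** (a) For $x\in[0,1)$, let $A_x=\{a\in\mathbb Z:x+a\in\Omega\}$. For $\gamma,\gamma'\in\Gamma$, consider the function
$$x\mapsto\sum_{a\in A_x}e((\gamma-\gamma')(x+a)).$$
Its Fourier coefficients are inner products on $\Omega$ of exponentials from $\Gamma+\mathbb Z$. Thus $|A_x|$ is almost everywhere a positive constant, and $\Gamma$ is orthogonal on almost every $A_x$.

If this constant exceeded $n$, choose a set $A$ that equals $A_x$ on a set $F$ of positive measure, and a nonzero vector $(f_a)_{a\in A}$ orthogonal to $\Gamma$. The function $x+a\mapsto f_a1_F(x)$ would be orthogonal to all of $\Gamma+\mathbb Z$, contradicting completeness. So $(A_x,\Gamma)$ is a spectral pair for almost every $x$.

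Let $N$ be a common denominator of $\Gamma$. Apply Theorem 1 to $(A_x\bmod N,\ N\Gamma)$. It gives a single periodic set $T\subset\mathbb Z$ with $A_x\oplus T=\mathbb Z$ for almost every $x$. Hence $\Omega$ tiles $\mathbb R$ by $T$.

(b) Put $\Omega=A+[0,1)$. If $\Gamma$ is a spectrum of $A$, then $\Gamma+\mathbb Z$ is a spectrum of $\Omega$.

Suppose that $\Omega$ is spectral. Fu and Song [6] prove that every bounded spectral subset of $\mathbb R$ of measure one has a spectrum contained in $\mathbb Q$. After rescaling, $\Omega$ has a spectrum $\Lambda\subset\mathbb Q$. Let $\Gamma$ be its set of residues modulo 1. The Fourier transform of $1_{[0,1)}$ vanishes only at integers, so $\Gamma$ is orthogonal on $A$. Thus $\Gamma$ is finite and $\Gamma+\mathbb Z$ is orthogonal on $\Omega$. Completeness gives $\Lambda=\Gamma+\mathbb Z$. The proof of (a) now shows that $|\Gamma|=n$ and that $A$ tiles $\mathbb Z$. (For such reductions in general, see [3].)

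Finally, a tile of $\mathbb Z$ whose cardinality has at most two distinct prime factors satisfies the Coven–Meyerowitz conditions [2], and sets satisfying these conditions are spectral [9]. ∎

**Proof of Corollary 4.** Tiles of these groups are spectral by [10, Theorem 1.5]. Conversely, let $(A,B)$ be a spectral pair of size $n$. By Theorem 2 we may assume that $m\mid n$, since a tiling by an injective projection of $A$ lifts to a tiling by $A$.

Let $I=\{1\le j\le k:\Phi_{p^j}\mid B\}$. Then $p^{|I|}m$ divides $n$. Let $\mathcal L$ consist of the primes dividing $m$ and the levels $(p^j)^*$ with $j\in I$. A nonzero difference of $A$ either is not divisible by $m$, or has order $p^j$ with $j\in I$. In both cases it has a level in $\mathcal L$. Lemma 6.1 gives
$$n\le\pi(\mathcal L)=p^{|I|}m\le n,$$
so $A$ tiles. ∎
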